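\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem*{thmain}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Tuning in arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bounded Fatou components of a postcritically finite polynomial of any degree can be replaced by arbitrary connected filled Julia sets of the matching degrees, provided that no (pre)parabolic point has to be put where two components touch. For hyperbolic polynomials this proviso is also necessary. In such generality, tuning was previously known only when no two components touch. As a consequence, the straightening map of every hyperbolic lamination is onto, apart from finitely many explicit algebraic hypersurfaces.
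\end{abstract}

\maketitle

\section{Introduction}

The lamination of a polynomial records which external rays land together. It is silent about the dynamics inside its infinite gaps. In degree two the missing information is supplied by \emph{tuning} \cite{dh85,hai00a}. Take a hyperbolic lamination and a quadratic polynomial with connected Julia set, and put a copy of the filled Julia set in each infinite gap. With at most one exception, the result is again the filled Julia set of a quadratic polynomial. This operation produces the small copies of the Mandelbrot set, and explains how they fit into Thurston's model \cite{thu85}.

A similar description of the connectedness locus is sought in higher degrees. Blokh, Oversteegen and Timorin \cite{bot26} assign a canonical \emph{root lamination} to each critical portrait, and obtain further laminations by tuning inside its hyperbolic gaps. The model of the cubic connectedness locus in \cite{botw23} collapses the analogs of the small Mandelbrot sets. To return from laminations to polynomials, one has to know which polynomials lie over a given lamination with hyperbolic gaps. In other words, one has to know when tuning can be performed on complex polynomials.

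Let $P$ be a postcritically finite polynomial. A \emph{filling} of $P$ assigns to every bounded Fatou component $U$ a polynomial $g_U$ of the same degree as $P|_U$, so that all critical orbits of the resulting system are bounded. Then $U$ gets a connected filled Julia set $K_U$, and the internal angles of $U$ become the external angles of $K_U$. A point on the boundaries of two bounded Fatou components is called a \emph{contact point}. A filling is \emph{admissible} if every ray of $K_U$ that corresponds to a contact point lands at a repelling periodic point or at an iterated preimage of one. This condition involves only finitely many cycles of rays. A \emph{tuning} of $P$ by $g$ is a polynomial that has all the ray identifications of $P$ and has copies of the sets $K_U$ in place of the components $U$; see Definition \ref{d:tuning}.

\begin{thmain}
A postcritically finite polynomial can be tuned by each of its admissible fillings. If the polynomial is hyperbolic, then it can be tuned by no other filling.
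\end{thmain}

Nothing else is assumed about the filling. It may have Cremer points, it may be infinitely renormalizable, and the sets $K_U$ may fail to be locally connected or have positive area. The first claim is Theorem \ref{t:exist}, and the second is Theorem \ref{t:necessary}. The consequence for straightening maps is Theorem \ref{t:straight}.

\section{Previous work and notation}\label{s:prev}

Higher degree analogs of the small Mandelbrot sets were predicted by Milnor \cite{mil92}. Epstein and Yampolsky \cite{ey99} constructed cubic polynomials by joining two quadratic ones at a repelling fixed point; see also \cite{hai00b}. The general framework is due to Inou and Kiwi \cite{ik12}. They defined the \emph{straightening map}, which recovers the filling from a renormalizable polynomial. For hyperbolic $P$ they proved that it is injective and that its image contains all hyperbolic fillings. Inou \cite{ino09} showed that straightening maps are typically discontinuous, so the argument that gives surjectivity in degree two is not available.

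A polynomial without contact points is called \emph{primitive}. Inou and Kiwi conjectured that straightening is onto in the primitive hyperbolic case. This was proved by Shen and Wang \cite{sw21}, and extended to primitive non-hyperbolic polynomials by Wang \cite{wan21}. Contact points, however, are common. They occur in all satellite bifurcations, and Luo and Park \cite{lp22} build all postcritically finite polynomials of zero core entropy by tunings with touching components. To our knowledge, tuning by general fillings in the presence of contact points was known only for special configurations such as those above. Our proof treats both cases at once, and does not use \cite{sw21,wan21}.

The idea of inserting sectors along rays goes back to Branner and Douady \cite{bd88}. The idea of widening an access beforehand is taken from \cite{ey99}, and deformations with support of small area play a role in \cite{sw21}. The last step of our surgery is the usual one \cite{shi87}.

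Put $\T=\R/\Z$ and $\si_d(\theta)=d\theta$. Let $\M_d$ be the set of monic centered polynomials of degree $d\ge 2$ with connected Julia sets. For $f\in\M_d$ we write $K_f$ for the filled Julia set and $R_f(\theta)$ for the external rays. Two rational angles are equivalent in the \emph{rational lamination} $\lambda_f$ if their rays land together. We use \cite{mil06} for the basic facts about landing of rays and parabolic points.

From now on, $P\in\M_d$ is postcritically finite, $K$ is its filled Julia set, and $J=\partial K$. Let $\Fc$ be the set of bounded Fatou components of $P$; we assume that it is nonempty. Let $\de(U)$ be the degree of $P|_U$. The finite set $\Tc\subset\Fc$ consists of the components that contain a critical point or an iterated image of one. It includes all periodic components. Fix homeomorphisms $\ga_U:\T\to\partial U$ that preserve orientation and satisfy
\[
P\circ\ga_U=\ga_{P(U)}\circ\si_{\de(U)} .
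\]
The \emph{limb} of $U$ at $t$ consists of $\ga_U(t)$ and the components of $K\sm\ol U$ attached to this point. The angles of the rays that land in the limb form a closed arc $I_U(t)$, possibly a point. The non-degenerate arcs $I_U(t)$ are cut off by the edges of the gap that corresponds to $U$.

Each $U\in\Fc$ has a center. An arc in $K$ is \emph{regulated} if it meets each $U$ along internal rays. The \emph{Hubbard tree} $H_P$ is the regulated hull of the critical orbits. The \emph{level} of a (pre)periodic point or angle is its preperiod. We collect some standard facts; see \cite{dh84,poi10}.

\begin{lem}\label{l:std}
The following claims hold.
\begin{enumerate}
\item Let $V$ be a finite forward invariant set of centers and points of $J$ that contains all critical points. Its regulated hull is a finite forward invariant tree. The points of $V$ and the branch points form a forward invariant set of vertices. The map $P$ is injective on every edge, and an edge with both endpoints in $J$ has an interior point that is eventually mapped to a vertex.
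\item A (pre)periodic point of $J$ is the landing point of finitely many rays, all of the same level as the point. It lies on the boundaries of finitely many components from $\Fc$. If the point is periodic, then so are these components.
\item A periodic point of $J$ at which two rays land belongs to $H_P$.
\item A point of $\partial U$ at which two rays land is (pre)periodic.
\item If the limb of $U$ at $t$ contains no critical points, then $\si_d$ maps $I_U(t)$ homeomorphically onto $I_{P(U)}(\de(U)t)$.
\end{enumerate}
\end{lem}

\section{Problem statement and main results}

\begin{dfn}[Fillings]\label{d:filling}
A \emph{filling} of $P$ is a family $g=(g_U)_{U\in\Fc}$ of monic centered polynomials with $\deg g_U=\de(U)$, such that all critical orbits of the map
\[
(U,z)\mapsto (P(U),g_U(z))
\]
of $\Fc\times\C$ are bounded. Here $g_U$ is the identity if $\de(U)=1$. We denote this map by $g$ too. Let $K_U$ be the set of $z$ for which the orbit of $(U,z)$ is bounded.
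\end{dfn}

Each $K_U$ is a full non-degenerate continuum. In the B\"ottcher coordinates on the complements of these continua, $g_U$ is the map $z\mapsto z^{\de(U)}$. Let $R_U(t)$ be the external rays of $K_U$. For rational $t$, the ray $R_U(t)$ lands at a point $z_U(t)$ whose level equals that of $\ga_U(t)$. The orbit of this point ends in a repelling or a parabolic cycle.

\begin{dfn}[Admissible fillings]
A filling is \emph{admissible} if the orbit of $z_U(t)$ ends in a repelling cycle whenever $\ga_U(t)$ is a contact point.
\end{dfn}

By Lemma \ref{l:std}(4), contact points have rational internal angles. The image of a non-critical contact point is a contact point. Hence it suffices to check admissibility at the periodic points that are contact points or belong to critical orbits. All of them lie in $H_P$, and there are finitely many of them. If $P$ is hyperbolic, then only the periodic contact points matter.

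Let $f\in\M_d$ and $\lambda_P\subset\lambda_f$. If $I_U(t)$ is non-degenerate, then the rays of $f$ at its endpoints land together and cut the plane in two. The open part that contains the rays with angles inside $I_U(t)$ is the \emph{wake} $W_f(U,t)$. The \emph{small filled Julia set} $K_f(U)$ is the set of points of $K_f$ that belong to no wake $W_f(U,t)$.

\begin{dfn}[Tunings]\label{d:tuning}
A polynomial $f\in\M_d$ is a \emph{tuning of $P$ by $g$} if $\lambda_P\subset\lambda_f$ and there are quasiconformal homeomorphisms $\phi_U:\C\to\C$, $U\in\Tc$, such that:
\begin{enumerate}
\item $\phi_U(K_U)=K_f(U)$, and $\bar\partial\phi_U=0$ almost everywhere on $K_U$;
\item $f\circ\phi_U=\phi_{P(U)}\circ g_U$ on $K_U$;
\item if $t=0$ or $\ga_U(t)\in H_P$, then the rays of $f$ at the endpoints of $I_U(t)$ land at $\phi_U(z_U(t))$, through the same access to $K_f(U)$ as $\phi_U(R_U(t))$.
\end{enumerate}
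\end{dfn}

Condition (3) fixes the way in which $K_U$ is turned when it is inserted. We do not ask for polynomial-like restrictions of $f$. They need not exist, because a ray that corresponds to a contact point may land at a critical point of $g$. Theorem \ref{t:straight} shows that they exist for hyperbolic $P$ if this does not happen.

Let us outline the construction. We cut $K$ at finitely many points, and replace every piece by a model. Some models are pinched neighborhoods of the sets $K_U$, and the others are Euclidean polygons. The models are glued into a sphere $\Si$, and their pullbacks into a sphere $\Si'$ that covers $\Si$ holomorphically. To obtain a dynamical system, we need a quasiconformal map $\Si'\to\Si$ that is conformal on the pullbacks of the models. For this it suffices that, at each strictly preperiodic cut point, the room available in $\Si$ be wider than what has to be put there.

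This requirement is circular: making room near $K_U$ also widens the copies of $K_U$ that need room. We break the circle by making room only very close to the cut points. The deformation then has a fixed dilatation and a support of arbitrarily small area, so it hardly changes the widths at periodic points. Those at preperiodic points are handled by induction on the level.

\section{Pieces}\label{s:pieces}

Let $Z\subset J$ be a finite nonempty set of (pre)periodic points. The components of $K\sm Z$ are called \emph{pieces}. The \emph{vertices} of a piece are the points of $Z$ in its closure.

\begin{lem}\label{l:Z}
There are finite forward invariant sets $Z\subset J$ and $\Vc\subset\Fc$ with $\Vc\supset\Tc$ and with the following properties.
\begin{enumerate}
\item The set $Z$ contains all critical points in $J$. For $U\in\Tc$ it contains $\ga_U(0)$ and $H_P\cap\partial U$.
\item Distinct $U\in\Vc$ lie in distinct pieces $X_U$, and all vertices of $X_U$ belong to $\partial U$.
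\item Any other piece has one or two vertices, of which at most one is periodic. If there are two, then the regulated arc between them contains infinitely many points of $J$.
\item A point of $Z$ on the boundary of a component from $\Fc\sm\Vc$ is a contact point.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the regulated hull of the critical orbits and of the points $\ga_U(0)$, $U\in\Tc$. We choose vertices of $H$ in four steps. After each step the set of vertices is finite and forward invariant.

First, take the points just listed, the branch points of $H$, and the points of $H\cap\partial U$ for $U\in\Tc$.

Second, in every edge with both endpoints in $J$ choose an interior point that is eventually mapped to a vertex, and add its orbit. The new vertices are not periodic.

Third, put in $\Vc$ every component whose closure contains one of the present vertices. Add the centers of these components, attaching an internal ray to $H$ at the old vertex if necessary. Then add the points of $H\cap\partial U$ for all $U\in\Vc$.

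Fourth, consider the edges that meet $J$ in finite sets. Add all their points in $J$ and the centers of all components that they cross, and put these components in $\Vc$. The image of such an edge is a union of such edges, so invariance is preserved.

Let $Z$ be the set of vertices in $J$. Claim (1) is clear. Claim (2) holds because $H$ contains $Z$ and the centers of all $U\in\Vc$, and leaves each such $U$ only through points of $Z$.

Any other piece contains no vertex of $H$. Hence it either misses $H$ and has one vertex, or meets $H$ in an open edge and has two vertices. By the fourth step this edge has infinitely many points in $J$. Each point of $Z$ added in the last two steps lies on the boundary of a component from $\Vc$. If it were periodic, then this component would belong to $\Tc$, and the point would have been chosen in the first step. So all periodic points of $Z$ come from the first step, and by the second step no two of them are adjacent. This gives (3).

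Finally, a point of $Z$ from the first two steps touches only components from $\Vc$, and any other point of $Z$ touches at least one such component. This gives (4).
\end{proof}

Fix such $Z$ and $\Vc$. The components $U\in\Vc$ and the pieces $X_U$ are called \emph{marked}. The other pieces are called \emph{free}. Put $Z'=P^{-1}(Z)\supset Z$, and call the components of $K\sm Z'$ \emph{subpieces}. Let $A$ and $A'=\si_d^{-1}(A)$ be the sets of angles of the rays that land in $Z$ and $Z'$. The rays with angles in a component of $\T\sm A$ land in one piece, and we say that the component \emph{belongs} to this piece. The same applies to $A'$ and subpieces. Put
\[
\Theta_U=\ga_U^{-1}(Z)\quad (U\in\Vc),\qquad
\Theta'_U=\si_{\de(U)}^{-1}(\Theta_{P(U)})\quad (P(U)\in\Vc).
\]
For marked $U$ we have $\varnothing\ne\Theta_U\subset\Theta'_U$. The angles in $\Theta'_U\sm\Theta_U$ are called \emph{new}; their levels are positive.

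The region cut out around a subpiece by the rays with angles in $A'$ is simply connected, and it is mapped properly onto the analogous region around a piece. Its only possible critical point is the center of a marked component. Therefore a subpiece over a free piece is mapped homeomorphically. A subpiece over a marked piece contains exactly one component $U$ with $P(U)\in\Vc$, is mapped with degree $\de(U)$, and has the vertices $\ga_U(t)$, $t\in\Theta'_U$. We call the subpiece \emph{central} if $U$ itself is marked.

\begin{lem}\label{l:free}
Let $X$ be a free piece.
\begin{enumerate}
\item If $X$ has a periodic vertex, then the subpiece of $X$ with this vertex is mapped onto a free piece.
\item If $X$ has two vertices, then the regulated arc between them passes through a subpiece that is mapped onto a free piece with two vertices.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise the vertex lies on the boundary of a component $U\subset X$. Then $U$ is periodic, hence marked, a contradiction.

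(2) In a subpiece over a marked piece, the arc between two vertices contains only two points of $J$. It remains to apply Lemma \ref{l:Z}(3).
\end{proof}

\section{Polygons and their ends}\label{s:poly}

All conformal structures below are measurable and have bounded dilatation with respect to the obvious piecewise smooth ones. All arcs along which we cut and paste are piecewise smooth, with nonzero angles at the corners. All identifications of such arcs are piecewise smooth, with nonzero one-sided derivatives.

\begin{dfn}[Ends]\label{d:end}
A \emph{regular end} is a half-strip $[t_0,\infty)\times[0,1]$ with a conformal structure that is invariant under a horizontal shift by some $p>0$. On the two boundary half-lines, the first coordinate is called the \emph{depth}. Ends that coincide at large depths are identified. The quotient by the shift is conformally a cylinder $(\R/p\Z)\times[0,w]$, and $w$ is called the \emph{width} of the end. The end is \emph{flat} if its structure is smooth and invariant under all horizontal shifts.
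\end{dfn}

A regular end of width $w$ has a conformal coordinate $\zeta$ with $0\le\operatorname{Im}\zeta\le w$ such that, on the boundary, $\operatorname{Re}\zeta$ differs from the depth by a bounded amount. To \emph{stretch} a flat end by $L$ means to declare $\operatorname{Re}\zeta+iL\operatorname{Im}\zeta$ conformal. This multiplies the width by $L$. Regular ends with a common period, glued in a row by depth preserving maps, form a regular end. Glued in a cycle, they form a punctured disk.

\begin{dfn}[Polygons]
A \emph{polygon} is a closed disk with a conformal structure and finitely many boundary points, called \emph{vertices}, whose neighborhoods are regular ends. A homeomorphism between the boundaries of two polygons is a \emph{matching} if it sends vertices to vertices, is piecewise smooth, and preserves the orientation and, near the vertices, the depth. A \emph{collar} of a polygon is a neighborhood of the boundary minus the vertices that contains a flat end along each boundary half-line.
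\end{dfn}

Every matching extends to a quasiconformal homeomorphism of the polygons (Lemma \ref{l:ext}). We need extensions that are conformal away from the boundary.

\begin{lem}\label{l:fit}
Let $Q'$ and $Q$ be polygons with one or two vertices, let $\eta:\partial Q'\to\partial Q$ be a matching, and let $C$ be a collar of $Q'$. Suppose that no end of $Q'$ is wider than the corresponding end of $Q$. Then $\eta$ extends to a quasiconformal homeomorphism $Q'\to Q$ that is conformal outside $C$.
\end{lem}

\begin{proof}
Stretch the flat ends contained in $C$. The width of each end of $Q'$ depends continuously on the corresponding factor and tends to infinity with it. So we can make the widths of corresponding ends equal. Let $\psi:Q'\to Q$ be conformal for the new structure and send vertices to the corresponding vertices. By the reflection principle, $\psi(\zeta)-\zeta$ is bounded in each end. Hence $u=\eta^{-1}\circ\psi|_{\partial Q'}$ changes the depth by a bounded amount. By Lemma \ref{l:ext}, $u$ is the boundary map of a quasiconformal self-map of $Q'$. By Lemma \ref{l:collar}, it extends to a quasiconformal self-map $\tilde u$ that is the identity outside $C$. The map $\psi\circ\tilde u^{-1}$ is the desired one.
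\end{proof}

At periodic vertices there will be no spare width and no collar. There we allow a small error.

\begin{lem}\label{l:fit2}
There is a constant $w_0>0$ with the following property. Let $Q'$, $Q$ and $\eta$ be as in Lemma \ref{l:fit}. Suppose that a neighborhood of one vertex, in both polygons, is the Euclidean half-strip $[0,\infty)\times[0,w_0]$, with $\eta$ equal to the identity on its two half-lines. Let $C$ be a collar along all of $\partial Q'$ except for the parts $t>7/8$ of these half-lines. Then there is a quasiconformal homeomorphism $Q'\to Q$ that is conformal outside $C$, coincides with $\eta$ on the boundary outside the two half-lines, and on them has the form $t\mapsto t+\eps_\pm(t)$, where
\[
\eps_\pm(t)=0\ \text{ for }t\le\tfrac12,\qquad
|\eps_\pm(t)|+|\eps_\pm'(t)|\le \tfrac1{10}e^{-t}.
\]
\end{lem}

\begin{proof}
Equalize the widths at the other vertex, if there is one, as before. Map $Q'$ conformally onto the strip $\R\times[0,w_0]$, sending the special vertex to $+\infty$ and the other vertex to $-\infty$. Normalize this map $\zeta_1$ by $\zeta_1(\zeta)-\zeta\to0$ as $\zeta\to+\infty$.

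In the coordinate $\xi=e^{-\pi\zeta/w_0}$ the half-strip is a half of the unit disk. The function $e^{-\pi\zeta_1/w_0}$ extends by reflection to a univalent function $\xi+O(\xi^2)$ on the whole disk. By the Koebe distortion theorem, $\zeta_1(\zeta)-\zeta$ and its derivative are $O(e^{-\pi\operatorname{Re}\zeta/w_0})$ for $\operatorname{Re}\zeta\ge1/4$, with an absolute constant when $w_0$ is small. The same holds for the analogous map $\zeta_2$ of $Q$. Hence $\psi=\zeta_2^{-1}\circ\zeta_1$ satisfies the same estimate for $\operatorname{Re}\zeta\ge1/2$.

On each half-line, let $\eps_\pm(t)$ be the product of $\psi(t)-t$ and a fixed smooth function that vanishes for $t\le1/2$ and equals $1$ for $t\ge3/4$. For small $w_0$ the required estimate holds. The required boundary map coincides with $\psi$ for $t\ge3/4$. On the rest of the boundary we correct $\psi$ inside $C$ by Lemma \ref{l:collar}, as in the previous proof.
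\end{proof}

\section{Models, or how to make room}\label{s:models}

In this section and the next, $g$ is an admissible filling.

\subsection{The exterior}
Write the points outside the open unit disk as $\exp(2\pi(y+i\theta))$, and call $y$ the \emph{height}. Take a finite set of angles $a$ with levels $k(a)$, a small $h>0$, and $\beta>0$. The corresponding \emph{saw} is the graph of
\[
y=\min\Big\{h,\ \min_a\,(1+k(a))\operatorname{dist}(\theta,a)\Big\}.
\]
It has a trapezoidal \emph{tooth} over each complementary arc of the given set. Between two consecutive teeth there is a triangular \emph{slot}. We define the depth on the sides of a slot as $\beta\log(h/y)$. This makes the slot a flat end.

Let $E$ be the closed region, including $\infty$, above the saw given by $A$, by $\beta=1/\log d$, and by a number $h$ much smaller than the distances between the angles in $A'$. Let $E'$ be its preimage under $z\mapsto z^d$. We measure depth on $\partial E'$ by the same formula, so that $z^d$ lowers the depth by $1$. Since $\si_d$ lowers positive levels, $E\subset E'$. The boundaries of $E$ and $E'$ meet only at the tips of the slots of $E$ and along the sides of the slots of level $0$, at depths at least $1$.

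\subsection{Marked pieces}
If a marked component $U$ eventually falls into a cycle of period $q$ and total degree $D$, put $\beta_U=q/\log D$. Choose very small numbers $h_U>0$ with
\[
h_{P(U)}=\de(U)\,e^{-1/\beta_U}h_U ;
\]
these equations are consistent along each cycle. In the B\"ottcher coordinate of $K_U$, draw the saw given by $\Theta_U$, $h_U$ and $\beta_U$. The \emph{model} $S_U$ of the piece $X_U$ is the union of $K_U$ and the closed region under this saw. The slot at $t$ stays within bounded hyperbolic distance of $R_U(t)$, so it converges to $z_U(t)$. Thus $S_U$ is a closed disk, pinched at those points where several rays with angles in $\Theta_U$ land together.

For every $U$ with $P(U)\in\Vc$ put $S'_U=g_U^{-1}(S_{P(U)})$. This is the model of the subpiece that contains $U$. If $U$ is not marked, it is just a copy of $S_{P(U)}$.

If $U$ is marked, then $S'_U\subset S_U$, and $g_U$ lowers the depth by $1$. The closure of a component of $S_U\sm S_U'$ is called a \emph{belt}. There is one belt under each tooth of $S_U$. In the B\"ottcher coordinate it is a polygon with flat ends of two kinds. It has an end at each new angle under the tooth, namely a slot of $S'_U$. It also has an end at each endpoint of the tooth that has positive level.

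The slots cut a small neighborhood of a point $z_U(t)$, $t\in\Theta_U$, into sectors. We call them the \emph{ends of $S_U$}. Such an end is \emph{repelling} or \emph{parabolic} according to the cycle in the orbit of $z_U(t)$. The same terms apply to $S'_U$.

We now change the conformal structure of the sets $S_U$. The new structure depends on numbers $L_1,L_2,\ldots\ge1$ and $n$, to be chosen later. In each slot of $S'_U$ at a new angle of level $k$, stretch the part of depth greater than $n$ by $L_k$. On the rest of the belts keep the standard structure. Almost every point of $S_U\sm K_U$ comes to a belt after finitely many iterations of $g$, and we pull the structure back along this orbit. On $K_U$ keep the standard structure. The dilatation of the result is at most $\max L_k$, and the maps $g_U:S'_U\to S_{P(U)}$ are holomorphic for it. The sets $S'_U$ with unmarked $U$ carry the copied structure.

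Let $p$ be a common multiple of the periods of all periodic pairs $(U,t)$ with $t\in\Theta_U$.

\begin{lem}\label{l:small}
Every repelling end of $S_U$ is regular, with period $p$. Suppose that it has level $k$, that the numbers $L_j$ are fixed, and that $n\to\infty$. Then the conformal structure on the quotient annulus of the end converges almost everywhere, and the limit depends only on $L_1,\dots,L_k$.
\end{lem}

\begin{proof}
Let $k=0$. No ray with a new angle lands at a periodic point. So the ends of $S_U$ and $S'_U$ coincide near the vertex, and the same is true along its cycle. The local inverse of $g^p$ maps the end into itself, preserves its structure, and adds $p$ to the depth on both sides. Since the vertex is repelling, the quotient is an annulus, and the end is regular. Fix a fundamental domain; it can be chosen independently of $n$. The orbit of almost every point visits the belts at most once. If it does, it visits them at a finite depth. Hence the structure at this point is the standard one for all large $n$.

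An end of level $k\ge1$ is a row of finitely many ends of $S'_U$ and ends of belts. The former are mapped conformally by $g_U$ onto ends of level $k-1$. The latter are flat at large depths, and each is either stretched by $L_k$ or not stretched at all. The claim follows by induction.
\end{proof}

\subsection{Free pieces}
Let $w_0$ be the constant from Lemma \ref{l:fit2}, and let $w_1,w_2,\dots$ be positive numbers to be chosen later. The \emph{model} $S_X$ of a free piece $X$ is a Euclidean polygon with one end for each vertex of $X$. At a vertex of level $k$, the end is the half-strip $[0,\infty)\times[-w_k/2,w_k/2]$. The shape of the rest does not matter, with one exception: a half-strip of level $0$ must be followed by the trapezoid
\begin{equation}\label{e:trap}
-1\le x\le0,\qquad |s|\le w_0(2+x)/4 ,
\end{equation}
whose slanted sides lie on the boundary of $S_X$. The model of a subpiece over $X$ is a copy of $S_X$.

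\subsection{Two spheres}
Attach each model to the teeth of $E$ that belong to its piece, respecting their cyclic order. For $S_U$, the tooth between consecutive angles $t_1,t_2\in\Theta_U$ is attached to the tooth of $E$ between $I_U(t_1)$ and $I_U(t_2)$. The attaching maps preserve the depth on the sides of the teeth and are piecewise linear on their tops. Denote the resulting space by $\Si$, and the union of the models by $N$. The tips of the slots of $E$ become the \emph{vertices} of $\Si$.

The space $\Si$ is a sphere. Indeed, it is obtained from a sphere by collapsing, in the disk complementary to $E$, the convex hulls of the classes of an unlinked partition of $A$. The partition is generated by the rays of $P$ that land together and by the pinch points of the sets $S_U$. A vertex of $\Si$ thus represents one or several points of $Z$, all of the same level.

Attach the models of the subpieces to $E'$ by the lifts of these attaching maps. We get a sphere $\Si'$, whose vertices represent the points of $Z'$. Let $N'\subset\Si'$ be the union of the models. Define $\pi:\Si'\to\Si$ as $z^d$ on $E'$, as $g_U$ on $S'_U$, and as the identity on the copies of free models. This is a branched covering of degree $d$. Apart from $\infty$, its critical points are among the vertices and the critical points of the maps $g_U$. The conformal structures of the parts define conformal structures on $\Si$ and $\Si'$ away from the vertices, and $\pi$ is holomorphic.

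\begin{lem}\label{l:vertex}
Suppose that a parabolic end of $S_U$ converges to a vertex $v$ of $\Si$. Then all points of $Z$ represented by $v$ lie on $\partial U$, none of them is a contact point, and no other marked model contains $v$. The same holds for $\Si'$, $Z'$ and the models $S'_U$. Moreover, the conformal structures of $\Si$ and $\Si'$ extend to all vertices.
\end{lem}

\begin{proof}
By admissibility, $\ga_U(t)$ is not a contact point for any ray $R_U(t)$ that lands at $v$. So these points are vertices of no other marked piece. Free models are not pinched, hence $v$ represents no further points. The same argument works in $\Si'$.

If all ends at a vertex of $\Si$ are regular, then they form a punctured disk. Otherwise, by the above, a neighborhood of the vertex is obtained from a neighborhood of a point in the plane of $K_U$ by replacing some slots with other regular ends. This is a quasiconformal change, so we again get a punctured disk. Punctured disks lift under $\pi$ to punctured disks.
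\end{proof}

\subsection{The choice of parameters}
The set $E$ lies both in $\Si$ and in $\Si'$, and so does $S'_U$ for every marked $U$. We compare what remains of the two spheres.

For a free piece $X$, let $\wh S_X\subset\Si'$ be the region bounded by the teeth of $E$ that belong to $X$. It contains the models of all subpieces of $X$. If $X$ has two vertices, then they remain distinct in $\Si'$ by Lemma \ref{l:free}(2), since a free model lies between them.

For a belt $B\subset S_U$, let $\wh B\subset\Si'$ be the region bounded by the same arcs of $\partial E$ and $\partial S'_U$. It consists of a part of $E'\sm E$ and of the models of the subpieces in the limbs of $U$ at the new angles of $B$. For each such angle $t$, draw an arc in $E'\sm E$ that joins the two sides of the end of $\wh B$ at $t$, at equal depths, and goes around all models in the limb at $t$. Make these arcs disjoint. They cut off regions $\wh Q_{U,t}\subset\wh B$ with one vertex each. Let $Q_{U,t}\subset B$ be the part of the slot at $t$ cut off at the same depth.

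\begin{lem}\label{l:param}
The regions $\wh S_X$ and $\wh Q_{U,t}$ are polygons. The parameters $w_k$, $L_k$ $(k\ge1)$ and $n$ can be chosen so that each of their ends of positive level is narrower than the corresponding end of $S_X$ or $Q_{U,t}$.
\end{lem}

\begin{proof}
An end of one of these regions is a row of slots of $E'$, or parts of slots, and of ends of models of non-central subpieces. We claim that none of the latter is parabolic.

For $\wh Q_{U,t}$, a parabolic end would belong to a model $S'_{U'}$ with $U'\ne U$ that shares a vertex with $S'_U$. This contradicts Lemma \ref{l:vertex}. For $\wh S_X$, the same lemma would show that the vertex of $X$ lies on the boundary of a component $U'\subset X$ and is not a contact point. Since $U'$ is not marked, this contradicts Lemma \ref{l:Z}(4). Hence all the ends are regular.

Consider such an end of level $k\ge1$. The ends of models that occur in it are copies of ends of level $k-1$ in $\Si$. By Lemma \ref{l:small}, the structure on its quotient annulus converges almost everywhere as $n\to\infty$, with bounded dilatation. Therefore its width converges too, and the limit depends only on the numbers $w_j$ and $L_j$ with $j<k$.

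The corresponding end of $S_X$ has width $w_k$. That of $Q_{U,t}$ has width $L_k$ times a positive constant, for every $n$. There are finitely many ends. So we can choose $w_k$ and $L_k$, successively for $k=1,2,\dots$, to make these widths strictly greater than the limits. After that we take $n$ large.
\end{proof}

\begin{ex}
Let $P(z)=z^2-1$, with $0\in U_0$ and $-1\in U_1$. A filling is a quadratic polynomial $g_{U_0}$ with connected Julia set. One can take $Z$ to consist of the fixed point where $U_0$ and $U_1$ touch. There are two pieces, both marked, and $\Theta_{U_0}=\{0\}$. The only new angle is the angle $1/2$ of $U_0$, and the limb at this angle is modeled on a copy of $S_{U_0}$. Lemma \ref{l:param} says that the slot at $1/2$ can be made wide enough to accommodate a copy of the very set in which it is cut.
\end{ex}

\section{Tunings exist}\label{s:exist}

Fix the parameters as in Lemma \ref{l:param}. Let $E_0\subset E$ be the union of the set $\{y\ge h\}$ and the middle halves $\{2(1+k(a))\operatorname{dist}(\theta,a)\le y\}$ of the slots of $E$. It is forward invariant under $z^d$.

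\begin{lem}\label{l:iota}
There is a quasiconformal homeomorphism $\iota:\Si'\to\Si$ with the following properties.
\begin{enumerate}
\item It is conformal on $N'$, and it is the identity on $S'_U$ for every marked $U$.
\item It maps $E$ onto itself and is the identity on $E_0$.
\item At a point of $E$ of height $hd^{-t}$, it changes $t$ by at most $1/10$ and has dilatation $1+O(e^{-t})$.
\end{enumerate}
\end{lem}

\begin{proof}
We start with the identity on $E$ and on the central models. These two definitions agree on the common boundary half-lines, because all attaching maps preserve the depth. They define matchings $\partial\wh B\to\partial B$ and $\partial\wh S_X\to\partial S_X$.

Consider a belt $B$. Each polygon $\wh Q_{U,t}$ has a collar in $E'$. Complete the given matching along the cutting arc, and use Lemma \ref{l:fit} to map $\wh Q_{U,t}$ onto $Q_{U,t}$, conformally outside the collar. The rest of $\wh B$ lies in $E'$, and we map it onto the rest of $B$ by Lemma \ref{l:ext}.

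Consider a free piece $X$ without periodic vertices. The slots of $E'$ at its vertices are strictly wider than those of $E$. So $\wh S_X$ has a collar in $E'\sm E$, and Lemma \ref{l:fit} applies again.

Now let $X$ have a periodic vertex. It has only one, by Lemma \ref{l:Z}(3). By Lemma \ref{l:free}(1), the model at this vertex of $\wh S_X$ is a copy of a free model with an end of level $0$. Place the half-strip and the trapezoid \eqref{e:trap} of this copy in the half-strip
\[
\Pi=[0,\infty)\times[-w_0/2,w_0/2]
\]
by the translation by $1$. They fill $\Pi$ except for two triangles over the segment $[0,1]$. In $E'\sm E$ there are two corresponding triangles. Each is spanned by a slanted side of the trapezoid and by the part of the adjacent side of a tooth of $E$ with depths between $0$ and $1$. Map them onto the former triangles by bi-Lipschitz maps that preserve the depth and agree with the translation on the trapezoid, and transfer the conformal structure by these maps. This changes the structure of $\wh S_X$ only outside $N'$, and makes $\Pi$ a neighborhood of the periodic vertex. So Lemma \ref{l:fit2} applies, with a collar in $E'\sm E$. It gives a map $\wh S_X\to S_X$ that is conformal on $N'\cap\wh S_X$ and has the boundary values $t\mapsto t+\eps_\pm(t)$ on two half-lines.

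Each of these half-lines is a side of a slot of $E$ at an angle $a$ of level $0$. On the adjacent part of the slot, where $r=\operatorname{dist}(\theta,a)/y$ lies between $1/2$ and $1$, replace the identity by
\[
(t,r)\mapsto\big(t+(2r-1)\eps_\pm(t),\ r\big),\qquad y=hd^{-t}.
\]
This map has the properties required in (2) and (3). We have obtained a homeomorphism that is uniformly quasiconformal outside finitely many piecewise smooth arcs and points, hence quasiconformal.
\end{proof}

Put $F=\pi\circ\iota^{-1}:\Si\to\Si$. It is a quasiregular map of degree $d$ that equals $z^d$ on $E_0$ and $g_U$ on each central model $S'_U$.

\begin{lem}\label{l:poly}
There is a quasiconformal homeomorphism $\Psi:\Si\to\C\cup\{\infty\}$ such that $f=\Psi\circ F\circ\Psi^{-1}$ belongs to $\M_d$. Moreover:
\begin{enumerate}
\item $K_f\subset\Psi(\iota(N'))$, and $\bar\partial\Psi=0$ almost everywhere on $K_U$ for all marked $U$;
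\item for $a\in A'$, the map $\Psi\circ\iota$ sends the ray of angle $a$ in $E'$ onto $R_f(a)$;
\item each finite critical value of $f$ is the $\Psi$-image of a vertex of $\Si$ or of a point of $K_U$ with marked $U$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $F$ is holomorphic on $\iota(N')$ and sends the rest of $\Si$ to $E$. It maps $E$ into itself and multiplies heights there by at least $d^{9/10}$. By Lemma \ref{l:iota}(3), the product of its dilatations along any orbit in $E$ is uniformly bounded, and every orbit in $E$ of positive height comes to $E_0$.

Pull the standard structure of $E_0$ back by all iterates of $F$. On the set of points that never come to the interior of $E_0$, keep the structure of $\Si$; this set lies in $\iota(N')$. We obtain an invariant structure of bounded dilatation. Let $\Psi$ straighten it, and normalize $\Psi$ to be tangent to the identity at $\infty$. Then $f$ is a monic polynomial of degree $d$, and we center it by a translation. Claim (1) is clear.

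On $E_0$ the map $\Psi$ is the inverse B\"ottcher coordinate of $f$. This gives (2) for $a\in A$, and the case $a\in A'$ follows by taking preimages. Claim (3) follows from the description of the critical points of $\pi$. The vertices of $\Si$ and the sets $K_U$ form a forward invariant set that avoids a neighborhood of $\infty$. Hence $f\in\M_d$.
\end{proof}

By Lemma \ref{l:poly}(2), two rays with angles in $A'$ that land together for $P$ also land together for $f$. We must extend this to all rational angles.

The rays of $f$ with angles in $A$, together with their landing points, cut the plane into regions. For a piece $X$, let $\Omega_X$ be the union of the regions that contain rays with angles in the arcs belonging to $X$. The set $\ol{\Omega}_X\cap K_f$ lies in the $\Psi$-image of the model of $X$. If $X$ is free, then $\Omega_X$ is a single simply connected region. Define $\Omega_Y$ for a subpiece $Y$ in the same way, using $A'$. If $Y$ is not central, then by construction $f$ maps $\Omega_Y$ conformally onto $\Omega_{P(Y)}$ and is injective on $\ol{\Omega}_Y\cap K_f$.

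\begin{lem}\label{l:wake}
Let $U$ be marked, and let $I_U(t)$ be non-degenerate. Then the rays of $f$ at the endpoints of $I_U(t)$ land together, and the wake $W_f(U,t)$ is disjoint from $\Psi(K_U)$. If $t\notin\Theta'_U$, then $f$ maps the closure of this wake homeomorphically onto the closure of $W_f(P(U),\de(U)t)$.
\end{lem}

\begin{proof}
For $t\in\Theta'_U$ the wake exists by Lemma \ref{l:poly}(2), and it is disjoint from $\Psi(S'_U)$ by construction. By Lemma \ref{l:std}(3,4) and Lemma \ref{l:Z}(1), in all other cases $\ga_U(t)$ is strictly preperiodic. We use induction on its level.

Let $t\notin\Theta'_U$, and put $U_1=P(U)$ and $s=\de(U)t\notin\Theta_{U_1}$. The limb of $U$ at $t$ contains no point of $Z'$ and no marked component. So $\si_d$ maps $I_U(t)$ homeomorphically onto $I_{U_1}(s)$. By induction, the wake $W=W_f(U_1,s)$ exists and misses $\Psi(K_{U_1})$. The arc $I_{U_1}(s)$ misses $A$, hence $W\subset\Omega_{X_{U_1}}$. By Lemma \ref{l:poly}(3), there are no critical values in $W$.

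Therefore there is an inverse branch of $f$ on $W$ that sends the rays with angles inside $I_{U_1}(s)$ to the rays with angles inside $I_U(t)$. Since $W$ is a Jordan domain on the sphere, the branch extends continuously to $\ol W$. Its image is the required wake. This wake misses $\Psi(K_U)$ because $f(\Psi(K_U))=\Psi(K_{U_1})$.
\end{proof}

\begin{lem}\label{l:lam}
We have $\lambda_P\subset\lambda_f$.
\end{lem}

\begin{proof}
Let the rays of $P$ with distinct rational angles $\theta_1,\theta_2$ land at $x$. We may assume that $x\notin Z'$.

Suppose that $x$ is periodic. Its orbit lies in $H_P\sm Z$ by Lemma \ref{l:std}(3). The part of $H_P$ in a marked piece $X_U$ is contained in $U$. Hence the orbit visits only free pieces. Let $X$ be the piece that contains $x$, and let $q$ be a common period of the two angles. Composing the inverse branches $\Omega_{P(Y)}\to\Omega_Y$ along the orbit, we get a holomorphic self-map $\varphi$ of $\Omega_X$ that is a branch of $f^{-q}$. It maps each of the rays $R_f(\theta_i)$ into itself, and the $\varphi$-orbit of a point on this ray converges to the landing point. In particular, $\varphi$ is not an elliptic automorphism. The boundary of $\Omega_X$ is locally connected, so by the Denjoy--Wolff theorem all orbits of $\varphi$ have the same limit. Thus the two rays land together.

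For strictly preperiodic $x$ we use induction on the level. The point $x$ is not critical, so the angles $d\theta_1$ and $d\theta_2$ are distinct. Their rays land together for $f$ by induction. Let $Y$ be the subpiece that contains $x$. If $Y$ is not central, then the claim follows from the injectivity of $f$ on $\ol{\Omega}_Y\cap K_f$. If $Y$ is the central subpiece of $U$, then both angles lie in one arc $I_U(t)$ with $t\notin\Theta'_U$, and the claim follows from the last part of Lemma \ref{l:wake}.
\end{proof}

\begin{thm}\label{t:exist}
For every admissible filling $g$ there is a tuning of $P$ by $g$.
\end{thm}

\begin{proof}
Let $f$ be as above, and let $U$ be marked. We show first that $K_f(U)=\Psi(K_U)$. The inclusion $\supset$ holds by Lemma \ref{l:wake}.

Conversely, let $z\in K_f(U)$. The set $\Psi(\iota(N'))\sm\Psi(S'_U)$ is covered by the wakes $W_f(U,t)$ with $t\in\Theta'_U$. Hence $z\in\Psi(S'_U)$ and $f(z)\in\Psi(S_{P(U)})$. Suppose that $f(z)$ lies in a wake $W=W_f(P(U),s)$. Then $s\notin\Theta_{P(U)}$. The component of $f^{-1}(W)$ that contains $z$ misses the rays with angles in $A'$ and their landing points. So it lies in $\Omega_Y$, where $Y$ is the central subpiece of $U$. By Lemma \ref{l:wake}, the $\de(U)$ components of $f^{-1}(W)$ in $\Omega_Y$ are wakes of $U$, a contradiction. Thus $f(z)\in K_f(P(U))$. Repeating the argument, we see that the $g$-orbit of $\Psi^{-1}(z)$ stays in the central models forever. Hence $z\in\Psi(K_U)$.

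Define $\phi_U$ on $S_U$ as $\Psi$. The complement of $S_U$ in the Riemann sphere of $K_U$ is a polygon whose ends are slots. The complement of $S_U$ in $\Si$ is also a polygon, since by Lemma \ref{l:vertex} its ends are rows of regular ends. The identity of $\partial S_U$ is a matching between them. Extend it by Lemma \ref{l:ext}, arrange that the extension fixes $\infty$, and compose with $\Psi$. This gives a quasiconformal homeomorphism $\phi_U$ of $\C$.

Conditions (1) and (2) of Definition \ref{d:tuning} hold by the above and by Lemma \ref{l:poly}. The angles $t$ in condition (3) belong to $\Theta_U$. For them, the curve $\phi_U(R_U(t))$ and the rays of $f$ at the endpoints of $I_U(t)$ approach $\phi_U(z_U(t))$ through the same end of the complement of $\Psi(S_U)$. This proves (3).
\end{proof}

\section{Parabolic points and straightening}\label{s:conv}

\begin{lem}\label{l:rep}
Let $f$ be a tuning of $P$ by $g$. If $U$ is periodic and $z\in K_U$ is a repelling periodic point of $g$, then $\phi_U(z)$ is not a parabolic point of $f$.
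\end{lem}

\begin{proof}
Let $q$ be the period of $(U,z)$. There is a backward $g^q$-orbit in $K_U\sm\{z\}$ that converges to $z$ exponentially fast. Quasiconformal maps are H\"older continuous. So its image is a backward $f^q$-orbit that converges to $\phi_U(z)$ exponentially fast. This is impossible if the multiplier has absolute value $1$.
\end{proof}

\begin{thm}\label{t:necessary}
Let $f$ be a tuning of $P$ by $g$. If $\ga_U(t)$ is a periodic contact point, then $z_U(t)$ is repelling. In particular, if $P$ is hyperbolic, then $g$ is admissible.
\end{thm}

\begin{proof}
Let $\ga_U(t)=\ga_{U'}(t')$ with $U'\ne U$. Both components are periodic, and the contact point lies in $H_P$. Put $z=z_U(t)$ and $z'=z_{U'}(t')$. By Definition \ref{d:tuning}(3), $\phi_U(z)=\phi_{U'}(z')$; call this point $v$. The arcs $I_U(t)$ and $I_{U'}(t')$ cover the circle, so $K_f(U)\cap K_f(U')=\{v\}$.

Suppose that $z$ is parabolic. Then $v$ attracts an open set. Being the landing point of a periodic ray, it is parabolic. By Lemma \ref{l:rep}, the point $z'$ is parabolic as well.

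By the Leau--Fatou flower theorem, $K_{U'}\sm\{z'\}$ contains disks that converge to $z'$ and have radii comparable to their distances from $z'$. The quasiconformal map $\phi_U^{-1}\circ\phi_{U'}$ sends $z'$ to $z$, and sends these disks to the complement of $K_U$. So this complement contains disks that converge to $z$ and have radii comparable to their distances from $z$. But the attracting petals at $z$ lie in $K_U$, and near $z$ they cover all directions except for finitely many. This is a contradiction.
\end{proof}

This completes the proof of the Main Theorem. For the rest of the section let $P$ be hyperbolic. We recall the setting of \cite{ik12}. A polynomial $f\in\M_d$ with $\lambda_P\subset\lambda_f$ is \emph{renormalizable} if the first hit maps between the sets $K_f(U)$ with $\de(U)>1$ have polynomial-like restrictions whose filled Julia sets are exactly these sets. These restrictions are hybrid equivalent to a unique filling $\chi(f)$, where the equivalence is required to respect the accesses of angle $0$ as in Definition \ref{d:tuning}(3). Inou and Kiwi proved that the straightening map $\chi$ is injective.

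We will also use the following criterion \cite[Theorem B]{bopt16}. \emph{A full invariant continuum $Y$ of a polynomial $G$ is the filled Julia set of a polynomial-like restriction of $G$ if and only if $Y$ is a component of $G^{-1}(G(Y))$ and contains the immediate basin of each attracting point in $Y$ and all parabolic domains at each parabolic point in $Y$.}

\begin{thm}\label{t:straight}
Let $P$ be hyperbolic, and let $g$ be an admissible filling. Suppose that $z_U(t)$ is not a critical point of $g_U$ whenever $\ga_U(t)$ is a contact point in $H_P$. Then there is a unique renormalizable polynomial $f$ with $\chi(f)=g$. Thus the image of $\chi$ contains all fillings outside finitely many algebraic hypersurfaces.
\end{thm}

\begin{proof}
Let $f$ be the polynomial from Section \ref{s:exist}. Suppose that $K_f(U)$ meets $K_f(U')$, where $U,U'\in\Tc$ are distinct. Let $\ga_U(t)$ be the point at which the arc of $H_P$ from $U$ to $U'$ leaves $\ol U$. The next piece along this arc is marked, because a free model would separate $S_U$ from $S_{U'}$. Hence $\ga_U(t)$ is a contact point, and
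\begin{equation}\label{e:meet}
K_f(U)\cap K_f(U')=\{\phi_U(z_U(t))\}.
\end{equation}
By assumption, $z_U(t)$ is not a critical point of $g_U$.

The local degree of $f$ at $\phi_U(z)$, $z\in K_U$, is at least the local degree of $g_U$ at $z$. By \eqref{e:meet}, the image of a critical point of $g_U$ lies in no other set $K_f(U')$ with $U'\in\Tc$. The critical points of $g$ have total multiplicity $d-1$. It follows that their images are all the critical points of $f$, and that the two local degrees agree at every point of every $K_U$, $U\in\Tc$. Therefore $K_f(U)$ is relatively open in $f^{-1}(K_f(P(U)))$, and so is a component of this set.

Let $U$ have period $q$. Then $K_f(U)$ is a component of its preimage under $f^q$. A bounded Fatou component of $f$ that meets a small filled Julia set is contained in it, since it cannot cross the boundary of a wake. This takes care of attracting points. Let $v\in K_f(U)$ be parabolic. Each cycle of parabolic domains contains a critical point. So each parabolic domain at $v$ lies in some $K_f(U')$ with $U'\in\Tc$, and then $v\in K_f(U')$. If $U'\ne U$, then \eqref{e:meet} and admissibility show that $\phi_U^{-1}(v)$ is repelling, contrary to Lemma \ref{l:rep}. By the criterion above, $f^q$ has a polynomial-like restriction with filled Julia set $K_f(U)$. Pulling its domain back gives the required restrictions for all components in $\Tc$. Thus $f$ is renormalizable.

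Let $\tilde g=\chi(f)$. Compose $\phi_U$ with the hybrid equivalence, extended quasiconformally to the plane. We get quasiconformal maps $h_U$ that send the filled Julia sets of $g$ to those of $\tilde g$ and satisfy $\bar\partial h_U=0$ almost everywhere on $K_U$. They conjugate $g$ to $\tilde g$ near $K_U$, outside finitely many slots. Hence the induced homeomorphisms of the circles of prime ends commute with the multiplication of angles. They fix the angle $0$, so they are the identity. As in \cite[Proposition 6]{dh85}, the map that equals $h_U$ on $K_U$ and identifies the B\"ottcher coordinates outside is then quasiconformal. It is conformal almost everywhere and tangent to the identity at $\infty$, so it is a translation. Since the polynomials are centered, $\tilde g=g$. Uniqueness is the injectivity of $\chi$.

Finally, an excluded filling has either a parabolic cycle or a (pre)periodic critical point, with period and preperiod bounded in terms of $P$. These conditions define finitely many algebraic hypersurfaces.
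\end{proof}

\section{Concluding remarks}

If $P$ is primitive and hyperbolic, then Theorem \ref{t:straight} excludes no filling, and we recover the bijectivity of straightening proved in \cite{sw21}. At the other extreme, take any $g_1,\dots,g_m$ from $\M_{d_1},\dots,\M_{d_m}$, $m\ge2$, whose rays of angle $0$ land at repelling fixed points. By \cite{poi10} there is a polynomial $P$ whose Hubbard tree is a star, with a fixed center in $J$ and with fixed critical points of local degrees $d_1,\dots,d_m$ at its tips. Theorem \ref{t:straight} then gives a polynomial of degree $1+\sum(d_i-1)$ in which polynomial-like copies of all the $g_i$ meet at one fixed point. For two quadratic polynomials this is an instance of the intertwining of \cite{ey99}.

Several questions are not settled here. We obtain uniqueness of the tuning only among renormalizable polynomials, where it comes from \cite{ik12}. For an inadmissible filling of a hyperbolic polynomial we rule out a quasiconformal tuning, but not a topological one; the root of a satellite copy of the Mandelbrot set shows that the latter may exist. Finally, the polynomial $P$ is assumed to be postcritically finite. Root laminations with Siegel gaps, or with critical chords whose endpoints are not (pre)periodic, lie outside the scope of our construction.

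\appendix

\section{Quasiconformal extensions}

Both lemmas below are consequences of the Beurling--Ahlfors extension theorem \cite{ahl06}.

\begin{lem}\label{l:ext}
A matching between two polygons extends to a quasiconformal homeomorphism.
\end{lem}

\begin{proof}
In each pair of corresponding ends, at large depths, use the identity in the coordinates of Definition \ref{d:end}. It is quasiconformal and agrees with the matching. What remains is a pair of closed disks and a homeomorphism of their boundaries. This homeomorphism extends quasiconformally to a one-sided neighborhood of each boundary point. So it is quasisymmetric in the uniformizing coordinates, and it extends to the disks.
\end{proof}

\begin{lem}\label{l:collar}
Let $C$ be a collar of a polygon $Q$. Let $u$ be the boundary map of a quasiconformal self-map of $Q$ that fixes the vertices and changes the depth by a bounded amount. Then $u$ extends to a quasiconformal self-map of $Q$ that is the identity outside $C$. If $u$ is the identity near a closed boundary half-line, then no collar is needed along this half-line.
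\end{lem}

\begin{proof}
Choose disjoint strips in $C$ along the sides of $Q$. Identify each of them quasiconformally with $\R\times[0,\pi]$ so that the side becomes $\R\times\{0\}$ and the depth becomes $|x|$ for large $|x|$. Then $u$ is quasisymmetric on all unit intervals, with a uniform constant, and $u(x)-x$ is bounded.

Pass to the upper half-plane by the exponential map. Consider the homeomorphism of $\R$ that equals $\exp(u(\log x))$ for $x>0$ and the identity for $x\le0$. It is quasisymmetric: away from $0$ this follows from the local quasisymmetry of $u$, and at $0$ from the boundedness of $u(x)-x$. Its quasiconformal extension is the required map on the strip. For the last claim, cut the strip across at a point near which $u$ is the identity, and prescribe the identity on the cut as well.
\end{proof}

\end{document}
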